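\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathrm d}
\newcommand{\E}{\mathrm e}
\newcommand{\im}{\mathrm i}
\newcommand{\id}{\mathbf 1}
\newcommand{\cE}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cX}{\mathcal X}
\newcommand{\fn}{\mathsf n}
\newcommand{\fm}{\mathsf m}
\newcommand{\fe}{\mathsf e}
\newcommand{\fs}{\mathsf s}
\newcommand{\fd}{\mathsf d}
\newcommand{\fr}{\mathsf r}
\newcommand{\dr}{\mathrm{dr}}
\newcommand{\lF}{\lambda_{\rm F}}
\newcommand{\veff}{v^{\rm eff}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\supp}{supp}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
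\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\title{The hydrodynamic limit for strongly correlated bosons\\ in a quantum waveguide}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study $N$ bosons in a three-dimensional waveguide of width $\eps$ and length $L\sim N$, with a repulsive interaction of scattering length $a$. The effective coupling $a/\eps^2$ is comparable to or larger than the line density, so that no nonlinear Schr\"odinger equation applies. We prove that, as $L\to\infty$ and $\eps\to0$, a gas which starts locally close to its ground state follows the one-dimensional Euler equations with the Lieb--Liniger pressure, on times of order $L$ and as long as the flow is smooth and free of vacuum. No relation between $L$ and $\eps$ is required and no ergodicity is assumed. This gives a dynamical counterpart of the ground state theorem of Lieb, Seiringer and Yngvason in its two strongly correlated regions.
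\end{abstract}

\section{Introduction}

We study $N$ identical bosons in a long and thin waveguide with periodic boundary conditions along its axis. With coordinates $z=(x,y)\in(\R/L\Z)\times\R^2$ and $p_j=-\im\partial_{x_j}$, the Hamiltonian is
\begin{equation}\label{H}
H(t)=\sum_{j=1}^N\Big(p_j^2+h^\perp_j+V\big(\tfrac tL,\tfrac{x_j}L\big)\Big)+\sum_{i<j}v(z_i-z_j),
\end{equation}
where
\[
h^\perp=-\Delta_y+\frac{|y|^2}{\eps^4}-\frac2{\eps^2}\ge0,\qquad v(z)=\frac1{a^2}\,w\Big(\frac za\Big).
\]
Here $w\ge0$ has scattering length one and $V$ is an external potential. The unit of length is such that the line density $N/L$ is of order one. For a fixed number of particles, the limit $\eps\to0$ with $2a/\eps^2\to c$ leads to the Lieb--Liniger Hamiltonian \cite{LL,SY}
\begin{equation}\label{HLL}
H_c=\sum_jp_j^2+2c\sum_{i<j}\delta(x_i-x_j).
\end{equation}
We are interested in $0<c\le\infty$. Neighbouring particles are then strongly correlated, and the gas cannot be described by a condensate wave function.

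Informally, our result is the following. Let $e_0(\rho)$ be the ground state energy per unit length of \eqref{HLL} at density $\rho$. Suppose that the initial state has, to leading order, the lowest energy compatible with a line density $\rho(0,x/L)$ and a momentum per particle $u(0,x/L)$. Then the same is true at time $t=L\tau$, with profiles that solve the Euler equations
\begin{equation}\label{euler}
\partial_\tau\rho+\partial_\xi(2\rho u)=0,\qquad
\partial_\tau u+\partial_\xi\big(u^2+e_0'(\rho)+V\big)=0
\end{equation}
on $\T=\R/\Z$. The velocity is $2u$ because the mass is $\frac12$. The limits $L\to\infty$ and $\eps\to0$ may be taken at any relative speed. In particular, the number of particles and the time may be sent to infinity first, in a guide of small but fixed width. There is then no reason for the evolution under \eqref{H} to stay close to the evolution under the integrable Hamiltonian \eqref{HLL}, whose higher conservation laws are broken in the guide.

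The ground state of bosons in elongated traps was analysed by Lieb, Seiringer and Yngvason \cite{LSY}. They found five asymptotic regions. The first three are weakly coupled. Regions 4 and 5, which correspond to $0<c<\infty$ and $c=\infty$, are the truly one-dimensional ones. Seiringer and Yin \cite{SY} obtained the convergence of excited eigenvalues and eigenfunctions, with errors that grow with the particle number. Results on the dynamics for large $N$ have so far concerned condensates. Chen and Holmer \cite{CH} and von Keler and Teufel \cite{KT} derived one-dimensional nonlinear Schr\"odinger equations for soft interactions, the latter in curved and twisted guides. Bo{\ss}mann \cite{Bo} treated more singular scalings. Bo{\ss}mann and Teufel \cite{BT} reached Region 2, the Gross--Pitaevskii scaling, under the condition that $N$ is smaller than a power of the aspect ratio of the guide. In Regions 4 and 5 the equations \eqref{euler} have long been used to compute the collective motion of cold gases, see e.g.\ \cite{MS}, but we know of no derivation from \eqref{H}.

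The Euler equations have been derived from many-boson dynamics in semiclassical limits of mean-field or Gross--Pitaevskii type, see \cite{CSWZ,CSZ} and the references there. For a strongly correlated quantum gas, Nachtergaele and Yau \cite{NY} obtained them, for fermions, from unproved hypotheses. The main one is an ergodic hypothesis on the stationary states of the infinite system. Among integrable systems, the hydrodynamic limit of the classical Toda lattice was recently established in \cite{AN}.

Our argument uses a relative energy as in \cite{Da} and, like \cite{OVY,NY}, reduces the problem to one about stationary states. In place of an ergodic hypothesis we prove that the pressure of every translation-invariant stationary state of \eqref{HLL} is determined by its rapidities. The formula is the one predicted by generalized hydrodynamics \cite{CDY,BCDF} and derived for Bethe eigenstates in \cite{BPP}. Here it is needed for states about which nothing is known except stationarity and finite energy. We borrow three ideas from the physics literature: the charges $\sum_j\E^{\im s\lambda_j}$ have finite range \cite{EMP}, charge densities can be defined by their action on Bethe functions \cite{DH}, and bilocal operators generate products of charges and currents \cite{BBL,SZ}. The statements we need about them are proved below.

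\section{Main result}

We first recall the equation of state \cite{LL}. For $0<c<\infty$ let
\[
\varphi(\lambda)=\frac{2c}{c^2+\lambda^2},\qquad \cK f=\frac1{2\pi}\,\varphi*f .
\]
Given $\lF>0$, let $\nu_0$ vanish outside $[-\lF,\lF]$ and solve $\nu_0=\frac1{2\pi}+\cK\nu_0$ on this interval. Then
\begin{equation}\label{eos}
\rho=\int\nu_0\,\D\lambda,\qquad e_0(\rho)=\int\lambda^2\nu_0\,\D\lambda .
\end{equation}
The function $e_0$ is smooth on $(0,\infty)$ with $e_0''>0$. As $c\to\infty$ it tends to $\pi^2\rho^3/3$, which is $e_0$ for $c=\infty$. In that case $H_c$ is the Laplacian with Dirichlet conditions at $x_i=x_j$. The chemical potential and the pressure are
\[
\mu=e_0'(\rho),\qquad P(\rho)=\rho e_0'(\rho)-e_0(\rho).
\]
We make the following assumptions.

\begin{itemize}
\item[\bf A1] {\em Interaction}: $w\in C^1_{\rm c}(\R^3)$ is radial and non-negative, $w(0)>0$, and $w$ has scattering length one.
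\item[\bf A2] {\em External potential}: $V\in C^\infty(\R\times\T)$ is real.
\item[\bf A3] {\em Flow}: $(\rho,u)$ is a smooth solution of \eqref{euler} on $[0,T]\times\T$ with $\rho>0$.
\end{itemize}

\begin{defn}
A sequence of parameters $(N,L,\eps,a)$ is {\bf admissible} with coupling $c\in(0,\infty]$ if $N/L$ is bounded and
\[
L\to\infty,\qquad \eps\to0,\qquad a/\eps\to0,\qquad 2a/\eps^2\to c .
\]
\end{defn}

For $c<\infty$ the condition $a/\eps\to0$ follows from the others. Unless stated otherwise, limits are taken along a fixed admissible sequence.

For a normalised symmetric wave function $\Psi$ and $f\in C(\T)$ put $f_j=f(x_j/L)$. The densities of particles, momentum and energy are the measures
\begin{gather*}
\fn(f)=\frac1L\Big\langle\sum_jf_j\Big\rangle_\Psi,\qquad
\fm(f)=\frac1{2L}\Big\langle\sum_j(f_jp_j+p_jf_j)\Big\rangle_\Psi,\\
\fe(f)=\frac1L\Big\langle\sum_j\big(p_jf_jp_j+f_jh_j^\perp\big)+\frac12\sum_{i\ne j}f_i\,v(z_i-z_j)\Big\rangle_\Psi .
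\end{gather*}
Let $\Psi(t)$ solve $\im\partial_t\Psi=H(t)\Psi$. A subscript $\tau$ indicates evaluation in $\Psi(L\tau)$. The energy relative to the flow is
\begin{equation}\label{cE}
\cE(\tau)=\fe_\tau(1)-2\fm_\tau(u)+\fn_\tau(u^2-\mu)+\int_\T P(\rho)\,\D\xi ,
\end{equation}
with $\rho$, $u$ and $\mu=e_0'(\rho)$ taken at time $\tau$.

\begin{itemize}
\item[\bf A4] {\em Initial data}: $\Psi(0)\in D(H(0))$ is symmetric and normalised, and $\delta_0:=\limsup\cE(0)<\infty$.
\end{itemize}

\begin{thm}\label{main}
Assume {\bf A1}--{\bf A4} along an admissible sequence with coupling $c\in(0,\infty]$. There is a constant $C$, depending only on $w$, $c$, $T$ and $(\rho,u)$, such that for all $\tau\in[0,T]$
\begin{equation}\label{main1}
0\le\liminf\cE(\tau)\le\limsup\cE(\tau)\le C\delta_0 ,
\end{equation}
and for all real $f\in C(\T)$ with $|f|\le1$
\begin{equation}\label{main2}
\begin{split}
\limsup\Big\langle\,\Big|\frac1L\sum_jf\big(\tfrac{x_j}L\big)-\int_\T f\rho(\tau)\,\D\xi\Big|\,\Big\rangle_{\Psi(L\tau)}&\le C\big(\sqrt{\delta_0}+\delta_0\big),\\
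\limsup\Big|\fm_\tau(f)-\int_\T f\rho(\tau)u(\tau)\,\D\xi\Big|&\le C\big(\sqrt{\delta_0}+\delta_0\big).
\end{split}
\end{equation}
In particular, if $\delta_0=0$, the empirical line density converges in probability to $\rho(\tau)$ and the momentum density converges to $\rho(\tau)u(\tau)$.
\end{thm}

\begin{rem}
\begin{enumerate}[(a)]
\item Data with $\delta_0=0$ exist for all smooth initial profiles with $\rho(0)>0$ and $N/L\to\int\rho(0)$, see Appendix~\ref{app}. If $u(0)=0$, the ground state of \eqref{H} in the potential $-e_0'(\rho(0))$ minimises $\cE(0)$ and so has $\delta_0=0$. The theorem thus describes a gas that is prepared in its ground state and set in motion by changing the potential. The case $\delta_0>0$ shows that the flow is stable under a small amount of heat.

\item Since the sequence is arbitrary, the conclusions also hold for the iterated limit $\limsup_{\eps\to0}\limsup_{L\to\infty}$. There is no analogue of the conditions linking $N$ and $\eps$ in \cite{KT,Bo,BT}.

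\item The restriction to smooth flows appears to be necessary for a result that is uniform in $L$ and $\eps$. After the first shock the integrable model is expected to develop several Fermi seas \cite{DDKY}, whereas a very long guide of fixed width should thermalise.

\item We treat a straight guide with harmonic confinement. Hard spheres are excluded, because we need the momentum flux to be bounded by the energy (Lemma~\ref{virial}). We do not treat the weakly coupled Region 3. The proof uses compactness and gives no rate in $L$ or $\eps$.
\end{enumerate}
\end{rem}

\section{Structure of the proof and the main argument}

We prove a Gr\"onwall estimate for $\cE$. Its derivative contains the momentum flux
\[
\fs(f)=\frac1L\Big\langle2\sum_jp_jf_jp_j-\sum_{i<j}f_{ij}\,(x_i-x_j)\,\partial_xv(z_i-z_j)\Big\rangle_\Psi ,
\]
where $f_{ij}$ is the mean of $f$ over the short arc from $x_i/L$ to $x_j/L$. We have to replace $\fs$ by the pressure with an error that is \emph{linear} in $\cE$. At a fixed time the error can be of order $\sqrt\cE$, as the ground state for a slightly different coupling shows, and this is not enough for Gr\"onwall's lemma. We therefore average in time and study the local states that arise in the limit.

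Let $\cF(\Lambda)$ be the bosonic Fock space over $L^2(\Lambda)$, where $\Lambda\subset\R$ is a bounded interval. A \emph{state} $\omega$ is a consistent family of density matrices on the spaces $\cF(\Lambda)$. We write $N_\Lambda$ for the number operator and $E_\Lambda$ for the quadratic form of $H_c$ on $\cF(\Lambda)$ with Neumann conditions at $\partial\Lambda$. An operator or form is \emph{local in $\Lambda$} if it acts only on the tensor factor $\cF(\Lambda)$ and commutes with $N_\Lambda$. The $r$-neighbourhood of $\Lambda$ is $\Lambda_r$. We write $X\lesssim Y$ for $X\le CY$ with $C$ independent of the states and of the parameters that tend to a limit. A form $B$ is \emph{bounded by} a non-negative form $B'$ if $|B(\psi,\psi')|^2\lesssim B'(\psi,\psi)B'(\psi',\psi')$.

\begin{defn}
A state $\omega$ is {\bf homogeneous} if it is translation invariant and $\omega(E_\Lambda+N_\Lambda)<\infty$. We denote its particle number, energy and interaction energy per unit length by $\rho(\omega)$, $e(\omega)$ and $e_{\rm int}(\omega)$, with $e_{\rm int}=0$ for $c=\infty$. Its momentum flux is $s(\omega)=2e(\omega)-e_{\rm int}(\omega)$.
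\end{defn}

No dynamics of the infinite system is needed to define stationarity. A \emph{test operator} in $\Lambda$ is an operator $A$ that is local in $\Lambda$, bounded for each fixed value of $N_\Lambda$, and has the following property. For every particle number, the form $\im\langle H_c\psi,A\psi'\rangle-\im\langle\psi,AH_c\psi'\rangle$ on $D(H_c)$ agrees with a form $\im[H_c,A]$ that is local in $\Lambda$ and bounded by $1+E_\Lambda$ for each fixed value of $N_\Lambda$. A \emph{cutoff} for $\Lambda$ is a function
\[
F=f\Big(\sum_j\zeta(x_j)\Big),\qquad f,\zeta\in C_{\rm c}^\infty(\R),\quad 0\le f,\zeta\le1,\quad\zeta=1\text{ on }\Lambda_2 .
\]

\begin{defn}
A homogeneous state is {\bf stationary} if for all $\Lambda$, all test operators $A$ in $\Lambda$ and all cutoffs $F$ for $\Lambda$
\begin{equation}\label{stat}
\omega\big(F^2\,\im[H_c,A]\big)+\omega\big(A\,\im[H_c,F^2]\big)=0,
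\end{equation}
where $\im[H_c,F^2]=\sum_j\big(p_j(\partial_jF^2)+(\partial_jF^2)p_j\big)$.
\end{defn}

The theorem follows from two propositions. The first removes the transverse directions. Energy may be lost in the limit, to transverse excitations or to short-range correlations, but the loss of momentum flux is at most proportional to it.

\begin{prop}\label{reduce}
Let $\Psi(t)$ solve the Schr\"odinger equation with $\fe_\tau(1)$ bounded on $[0,T]$. Let $\alpha\ge0$ be a weight on $\R\times\T$ with integral one and support in $[0,T]\times\T$. Both $\alpha$ and $V$ may vary along the sequence, provided that they stay bounded in $C^1$. Then every subsequence has a further subsequence along which the integrals of $\fn_\tau(\alpha)$, $\fe_\tau(\alpha)$, $\fs_\tau(\alpha)$ over $\tau$ converge to limits $\rho_*$, $e_*$, $s_*$, and there is a stationary homogeneous state $\omega$ with
\begin{equation}\label{defect}
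\rho_*=\rho(\omega),\qquad e_*\ge e(\omega),\qquad |s_*-s(\omega)|\le C_w\big(e_*-e(\omega)\big).
\end{equation}
The constant $C_w$ depends only on $w$. For arbitrary wave functions with bounded $\fe(1)$ and a weight on $\T$, without time average, the first two relations hold with a homogeneous state $\omega$.
\end{prop}

The second proposition takes the place of the ergodic hypothesis.

\begin{prop}\label{pressure}
Let $\rho_0>0$. Every homogeneous state satisfies
\[
\delta(\omega):=e(\omega)-e_0'(\rho_0)\rho(\omega)+P(\rho_0)\ge0 .
\]
If $\omega$ is stationary, then, uniformly for $\rho_0$ in compact subsets of $(0,\infty)$,
\begin{equation}\label{linear}
\big|s(\omega)-P(\rho_0)-P'(\rho_0)(\rho(\omega)-\rho_0)\big|\lesssim\delta(\omega).
\end{equation}
\end{prop}

\begin{proof}[Proof of Theorem~\ref{main}]
For smooth $f$ the Schr\"odinger equation gives
\[
\partial_\tau\fn(f)=2\fm(f'),\qquad
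\partial_\tau\fm(f)=\fs(f')-\fn(f\partial_\xi V)-\frac{\fn(f''')}{2L^2},\qquad
\partial_\tau\fe(1)=-2\fm(\partial_\xi V).
\]
Since $|\fm(f)|^2\le\|f\|_\infty^2\fn(1)\fe(1)$, {\bf A4} and the last equation show that $\fe_\tau(1)$ is bounded on $[0,T]$. By Lemma~\ref{virial} below, all four measures then have bounded total variation. Define
\begin{align*}
\fd(f)&=\fe(f)-2\fm(uf)+\fn\big((u^2-\mu)f\big)+\textstyle\int P(\rho)f,\\
\fr(f)&=\fs(f)-4\fm(uf)+\fn\big((2u^2-P'(\rho))f\big)-\textstyle\int\big(P(\rho)-\rho P'(\rho)\big)f,
\end{align*}
so that $\cE=\fd(1)$. The first Euler equation implies $\partial_\tau\mu+2u\partial_\xi\mu=-2P'(\rho)\partial_\xi u$. Differentiating \eqref{cE} and inserting this and the second Euler equation, we find
\begin{equation}\label{dE}
\frac{\D}{\D\tau}\cE(\tau)=-2\,\fr_\tau(\partial_\xi u)+O(L^{-2}).
\end{equation}

Suppose for the moment that $\rho$ and $u$ in the definitions of $\fd$ and $\fr$ are constants, and let $\alpha$ be a fixed weight. At the cost of an error $O(1/L)$ we may take $u\in\frac{2\pi}L\Z$. The Galilean transform $\E^{-\im u\sum x_j-\im Nu^2t}\,\Psi(t,(x_j+2ut,y_j)_j)$ solves the Schr\"odinger equation with potential $V(\tau,\xi+2u\tau)$. Up to the same shift, its energy density is $\fe-2u\fm+u^2\fn$ and its momentum flux is $\fs-4u\fm+2u^2\fn$. Apply Proposition~\ref{reduce} to it. Along a subsequence, $\int\fd_\tau(\alpha)\D\tau$ tends to $\delta(\omega)+e_*-e(\omega)$, and $\int\fr_\tau(\alpha)\D\tau$ tends to the expression inside the modulus in \eqref{linear} plus $s_*-s(\omega)$. Hence Proposition~\ref{pressure} gives
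\begin{equation}\label{block}
\Big|\int\fr_\tau(\alpha)\,\D\tau\Big|\le C\int\fd_\tau(\alpha)\,\D\tau+o(1).
\end{equation}

For the actual flow, take a smooth partition of unity of mesh $\eta$ on $[0,\tau]\times\T$. Discard the pieces that touch the times $0$ and $\tau$, and freeze $\rho$, $u$ and $\partial_\xi u$ on the others. The errors are $O(\eta)$ because the measures are bounded. Summing \eqref{block}, using \eqref{dE} and letting $\eta\to0$ after the limit, we get
\[
\cE(\tau)\le\cE(0)+C\|\partial_\xi u\|_\infty\int_0^\tau\cE(\tau')\,\D\tau'+o(1).
\]
The lemmas of Fatou and Gr\"onwall give the upper bound in \eqref{main1}.

The same partition argument without time average shows that
\begin{equation}\label{lower}
\liminf\ \inf_\Psi\fd(1)\ge0\qquad\text{for all smooth profiles }\rho>0,\ u .
\end{equation}
Wave functions with large $\fe(1)$ have $\fd(1)\ge0$ and can be ignored here. This proves \eqref{main1}.

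It suffices to prove \eqref{main2} for smooth $f$. Regard $P$ as a function of $\mu$, with derivative $\rho$. For small $\eta$, replacing $(\mu,u)$ by $(\mu+2\eta uf+\eta^2f^2,u+\eta f)$ changes $\fd(1)$ by $-2\eta(\fm(f)-\int f\rho u)+O(\eta^2)$. By \eqref{main1} and \eqref{lower}, used with both signs of $\eta$, the second quantity in \eqref{main2} is $\lesssim\delta_0/|\eta|+|\eta|$. Optimising in $\eta$ gives the claim.

Similarly, replacing $\mu$ by $\mu\pm\eta f$ changes $\fd(1)$ by $\mp\eta\langle X\rangle+O(\eta^2)$, where $X=L^{-1}\sum f_j-\int f\rho$. Choose smooth functions with $\theta_+^2+\theta_-^2=1$ and $\theta_\pm(X)=0$ for $\pm X\le-\eta$. Apply \eqref{lower} with $\mu\pm\eta f$ to $\theta_\pm(X)\Psi$ and add the results. The IMS localisation error is $O(L^{-4})$, and $(\theta_+^2-\theta_-^2)X\ge|X|-2\eta$. So the same bound holds for $\langle|X|\rangle$.
\end{proof}

\section{Proofs of the Propositions}

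\subsection{Preliminaries}

We start with a local exclusion bound of a familiar type, cf.\ \cite{LS}.

\begin{lem}\label{excl}
For intervals with $|J|\le1$ we have $N_J(N_J-1)\lesssim|J|\,E_J$. In particular $N_J^2\lesssim1+E_J$ for any fixed bounded interval.
\end{lem}

\begin{proof}
Consider $r\ge2$ particles in an interval $I$ of length $t\le1$. Integrate the inequality
\[
\frac1t\int_I|\psi|^2\D x_i\le2|\psi|^2\big|_{x_i=x_{i+1}}+2t\int_I|\partial_i\psi|^2\D x_i
\]
over the other variables and sum over $i<r$. This gives $E_I\gtrsim(r-1)/t$. If $J$ contains $k\ge2$ particles, divide it into $\lfloor k/2\rfloor$ equal intervals. Their occupation numbers satisfy $\sum(r-1)_+\ge k/2$, and the claim follows.
\end{proof}

Next we turn to the guide. Let $E^\eps_\Lambda$ be the Neumann form of \eqref{H}, without $V$, for the particles in the slab $\Lambda\times\R^2$. For $W\in C_{\rm c}^\infty(\Lambda)$ with $|W|\le1$ and $U'=W$ put
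\begin{align*}
S^\eps_W&=2\sum_jp_jW(x_j)p_j-\sum_{i<j}\big(U(x_i)-U(x_j)\big)\partial_xv(z_i-z_j),\\
S_W&=2\sum_jp_jW(x_j)p_j+2c\sum_{i<j}W(x_i)\delta(x_i-x_j).
\end{align*}
The last term is absent for $c=\infty$. A homogeneous state has $\omega(S_W)=s(\omega)\int W$.

\begin{lem}\label{virial}
For $a\le\eps$ and $\eps$ small, $\pm S_W^\eps\le C_wE^\eps_{\Lambda_1}$ and $|\fs(f)|\le C_w\|f\|_\infty\fe(1)$.
\end{lem}

\begin{proof}
Let $w$ vanish for $|z|\ge R_0$ and be positive for $|z|\le r_0$. We have to show that the number of pairs at distance at most $R_0a$ is $\lesssim a^2E$, where $E$ is the energy. The argument only uses the energy within longitudinal distance $O(\eps)$ of the pairs, so it gives both claims.

Call a particle \emph{paired} if it belongs to such a pair. Tile space by cubes of diameter $r_0a$. By the Schwarz inequality for the occupation numbers of nearby cubes, the number of pairs is bounded by a constant times the number of pairs in a common cube plus the number of paired particles. The former is $\lesssim a^2\sum v(z_i-z_j)$. To bound the latter, put $Y=\eps/a$ and let $\chi_\eps\propto\E^{-|y|^2/2\eps^2}$ be the ground state of $h^\perp$.

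Suppose first that particle $i$ is paired and $|y_i|\le Y\eps$. Fix the other particles and choose a maximal $a$-separated subset $\{z_l\}$ of them. The relevant positions of $z_i$ are covered by balls $B_l=B(z_l,(R_0+1)a)$ of bounded overlap, on each of which $\chi_\eps$ varies by a bounded factor. Poincar\'e's inequality gives
\[
\int_{B_l}|\Psi|^2\D z_i\lesssim a^2\int_{B_l}\chi_\eps^2\,\big|\nabla_i(\Psi/\chi_\eps)\big|^2\D z_i+\int_{|z_i-z_l|\le r_0a}|\Psi|^2\D z_i .
\]
Since $\chi_\eps^2|\nabla_i(\Psi/\chi_\eps)|^2$ is the integrand of the form of $p_i^2+h_i^\perp$, the sum over $l$ and $i$ is $\lesssim a^2E$.

For $|y_i|>Y\eps$, split off the projection onto $\chi_\eps$ and use the gap $2/\eps^2$ of $h^\perp$. As $a^{-2}\le|y|^2/\eps^4$ in this region, we obtain
\[
a^{-2}\,\id(|y_i|>Y\eps)\le2a^{-2}\E^{-Y^2}+4h_i^\perp .
\]
Multiply this by the indicator $G_i$ of the event that $|x_i-x_j|\le R_0a$ for some $j\neq i$, which commutes with $h_i^\perp$. It remains to bound $\sum G_i$. For two particles in a Neumann slab of length $2R_0\eps$, the kinetic energy has a gap $\gtrsim\eps^{-2}$. Moreover $v\gtrsim\eps^{-2}\id(|z|\le r_0a)$, and this indicator has expectation $\gtrsim Y^{-3}$ in the free ground state. So the two-particle energy is $\gtrsim\eps^{-2}Y^{-3}$, and $r$ particles have at least $\lfloor r/2\rfloor$ times this energy. Two staggered tilings by such slabs give $\sum G_i\lesssim\eps^2Y^3E$. Since $a^{-2}\E^{-Y^2}\eps^2Y^3=Y^5\E^{-Y^2}$ is bounded, the proof is complete.
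\end{proof}

We rescale $y$ by $\eps$, so that the Hilbert spaces do not depend on $\eps$. One-dimensional wave functions are identified with their products with the transverse ground state. Let $K_\eps$ be the operator \eqref{H} for $k$ bosons in $\R^3$, with $V$ replaced by $x^2$, and let $K=H_c+\sum x_j^2$. We use the following result of Seiringer and Yin \cite[Corollaries 1 and 2]{SY}, which includes the case $c=\infty$.

\begin{lem}[\cite{SY}]\label{few}
For fixed $k$ and $i$, the $i$th eigenvalue of $K_\eps$ converges to that of $K$. Along a subsequence, orthonormal eigenvectors $\phi_i^\eps$ of $K_\eps$ converge in $L^2$ to an orthonormal eigenbasis $(\phi_i)$ of $K$.
\end{lem}

Finally, we need localisation in Fock space, see e.g.\ \cite{Le}. For a state $\omega$ and $\eta\in C_{\rm c}^\infty(\R)$ with $0\le\eta\le1$, there is a density matrix $\omega^\eta$ on the Fock space over the line whose $k$-particle reduced density matrices are those of $\omega$ multiplied by $\eta^{\otimes k}$ on both sides. It agrees with $\omega$ on any interval where $\eta=1$. Its energy is at most that of $\omega$ on $\supp\eta$, plus a constant times the energy and particle number of $\omega$ on $\supp\eta'$. The same holds in the guide.

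\subsection{Proof of Proposition~\ref{reduce}}

We pass to subsequences without further mention. Steps 1--3 do not use the time average, so they also prove the last statement of the proposition.

\medskip\noindent\emph{Step 1: The limit state.}
Take the reduced density matrix of $\Psi(L\tau)$ on the slab over $\Lambda+L\xi$, translate it back to $\Lambda$, and average with the weight $\alpha(\tau,\xi)$. Call the result $\omega_\eps$. By the bound on $\alpha$ and Lemma~\ref{virial},
\begin{equation}\label{averages}
\omega_\eps(N_\Lambda)\to|\Lambda|\rho_*,\qquad\limsup\omega_\eps(E^\eps_\Lambda)\le|\Lambda|e_*,\qquad\omega_\eps(S^\eps_W)\to s_*\textstyle\int W .
\end{equation}
The first two bounds give compactness in trace norm. Thus $\omega_\eps\to\omega$ on every slab. The limit has finite kinetic energy, and since the transverse gap diverges it is a one-dimensional state. It is translation invariant, because a fixed translation changes the weight by $O(1/L)$.

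Let $\eta=1$ on $\Lambda$. The expectation of $K_\eps$ in $\omega_\eps^\eta$ is bounded. As $v\ge0$, any $k$ particles have at least $\lfloor k/m\rfloor$ times the $m$-particle ground state energy. By Lemma~\ref{few} the latter converges to the lowest eigenvalue $E(m)$ of $K$. Lemma~\ref{excl} on unit intervals, together with the confining term in $K$, shows that $E(m)/m\to\infty$. Therefore
\begin{equation}\label{UI}
\lim_{m\to\infty}\limsup\,\omega_\eps\big(N_\Lambda\id(N_\Lambda\ge m)\big)=0,
\end{equation}
and $\omega(N_\Lambda)=|\Lambda|\rho_*$.

\medskip\noindent\emph{Step 2: Cutting at empty intervals.}
Let $F$ be a cutoff for $\Lambda$. There is an integer $M$ such that near $\supp F$ fewer than $M$ particles lie in $\Lambda_2$. In each of the two components of $\Lambda_2\setminus\Lambda_1$ choose $M$ smooth bumps $0\le\zeta_i^\pm\le1$ with disjoint supports, each equal to one on some interval. Put $\pi_i^\pm=\prod_j(1-\zeta_i^\pm(x_j))$. Near $\supp F$ at least one $\pi_i^+$ and one $\pi_i^-$ equal one. So the $M^2$ functions
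\[
\theta=F\,\pi_i^-\pi_{i'}^+\Big(\sum_l(\pi_l^-)^2\sum_l(\pi_l^+)^2\Big)^{-1/2}
\]
are smooth and satisfy $\sum\theta^2=F^2$. They depend on the particles in $\Lambda_1$ only through their number, and $|\partial_j\theta|+|\partial_j^2\theta|\lesssim\id(x_j\in\supp\zeta)$.

Each $\theta$ vanishes unless two fixed intervals are empty and fewer than $M$ particles lie between them. We call these particles \emph{inner}. For small $a$ they do not interact with the others. Let $\gamma_\eps$ be the reduced density matrix of the inner particles in $\theta\omega_\eps\theta$, regarded as an operator on $\bigoplus_{k<M}L^2_{\rm sym}(\R^{3k})$. It converges in trace norm to the operator $\gamma$ obtained in the same way from $\omega$.

\medskip\noindent\emph{Step 3: The energy.}
Integration by parts gives
\[
\Tr K_\eps\gamma_\eps=\omega_\eps\big(\theta^2E^\eps_{\rm in}\big)+\omega_\eps\Big(\sum_{j\text{ inner}}\big(\theta^2x_j^2-\theta\partial_j^2\theta\big)\Big),
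\]
where the first term is the energy integral of the inner particles with weight $\theta^2$. The same identity holds in one dimension, and the last term converges. By Lemma~\ref{few} and Fatou's lemma,
\[
\Delta_\theta:=\lim\Tr K_\eps\gamma_\eps-\Tr K\gamma\ge0 .
\]
Summation over $\theta$ yields
\begin{equation}\label{sumdefect}
0\le\sum_\theta\Delta_\theta\le\lim\omega_\eps(F^2E^\eps_{\Lambda_2})-\omega(F^2E_\Lambda).
\end{equation}
Letting $F\uparrow1$, we get $\omega(E_\Lambda)\le(|\Lambda|+4)e_*$. Hence $\omega$ is homogeneous and $e(\omega)\le e_*$.

\medskip\noindent\emph{Step 4: Stationarity.}
We have $\im\partial_t(\theta\Psi)=H\theta\Psi+D\Psi$ with $D=\sum_j(2(\partial_j\theta)\partial_j+\partial_j^2\theta)$. On $\theta\Psi$ the Hamiltonian is the sum of an inner and an outer part, and the outer part drops out of the partial trace. After averaging with $\alpha$, the time derivative is $O(1/L)$. So is the oscillation of $V$ over $\Lambda_2$. For $A=|\phi\rangle\langle\phi'|$, with $\phi,\phi'\in D(K_\eps)$ of equal particle number, we obtain
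\begin{equation}\label{commeq}
\Tr A[K_\eps,\gamma_\eps]=\Gamma_\eps(A)+\Tr A\big[{\textstyle\sum}x_j^2,\gamma_\eps\big]+O(\|A\|/L),\qquad\Gamma_\eps(A)=\omega_\eps(D^*A\theta-\theta AD).
\end{equation}
Let $N'$ count the particles in an interval containing $\supp\zeta$. It is conserved by $A$. The vectors $(N'+1)^{-1/2}D\Psi$ and $(N'+1)^{1/2}\theta\Psi$ are controlled by the local kinetic energy and particle number, so $|\Gamma_\eps(A)|\lesssim\|A\|$. Taking $\phi=\phi_i^\eps$ in \eqref{commeq} shows that
\begin{equation}\label{graph}
\|K_\eps\gamma_\eps\phi_i^\eps\|\quad\text{is bounded for each }i .
\end{equation}

Next, $\Gamma_\eps(A)$ converges to $\Gamma(A)=\omega(D^*A\theta-\theta AD)$. Indeed, by \eqref{UI} we may assume $N'$ bounded. The square roots of the local density matrices then converge in Hilbert--Schmidt norm, and their first $x$-derivatives converge weakly. This suffices because $D$ is of first order. With Lemma~\ref{few} we can pass to the limit in \eqref{commeq} for eigenvectors, and we find
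\[
\Tr A[H_c,\gamma]=\Gamma(A)
\]
for $\phi,\phi'\in D(K)$. Both sides only involve a bounded interval. Multiplying by a smooth product cutoff, we can therefore allow $\phi,\phi'\in D(H_c)$.

The functional $\Gamma$ is given by a trace class operator. So the identity extends to $\Pi A\Pi$, where $A$ is a test operator in $\Lambda$ and $\Pi=\id(H_c\le m)$. Since $\gamma$ has finite energy, $m\to\infty$ gives $-\omega(\theta^2[H_c,A])=\Gamma(A)$. Finally, $A$ commutes with $\theta$ and $D$, and $D^*\theta-\theta D=[H_c,\theta^2]$. Summation over $\theta$ gives \eqref{stat}.

\medskip\noindent\emph{Step 5: The momentum flux.}
Let $X_U=\frac12\sum_j(U(x_j)p_j+p_jU(x_j))$. Its unitary group preserves the form domains of $K_\eps$ and $K$. Differentiating the forms along this group gives the virial identity
\[
S_W(\phi_i,\phi_l)=\im(E_i-E_l)\langle\phi_i,X_U\phi_l\rangle+\Big\langle\phi_i,\sum_j\big(\tfrac12W''(x_j)+2x_jU(x_j)\big)\phi_l\Big\rangle
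\]
for eigenvectors of $K$ with eigenvalues $E_i,E_l$, and the same identity for $S_W^\eps$ and $K_\eps$. Since $X_U\phi_l^\eps$ converges weakly, $S_W^\eps(\phi_i^\eps,\phi_l^\eps)\to S_W(\phi_i,\phi_l)$.

By \eqref{graph}, the eigenvector expansion of $\gamma_\eps\phi_i^\eps$ converges in the form norm of $K_\eps$, uniformly along the sequence. With Lemma~\ref{virial} it follows that
\[
S_W^\eps(\phi_i^\eps,\gamma_\eps\phi_i^\eps)\to S_W(\phi_i,\gamma\phi_i).
\]
Let $\Pi_\eps$ project onto the first $m$ eigenvectors in each sector, and write
\[
\gamma_\eps=\big(\Pi_\eps\gamma_\eps+\gamma_\eps\Pi_\eps-\Pi_\eps\gamma_\eps\Pi_\eps\big)+\Pi_\eps^\perp\gamma_\eps\Pi_\eps^\perp .
\]
We have just shown that the contribution of the bracket to $\Tr S^\eps_W\gamma_\eps$ converges. By Lemma~\ref{virial}, the last term contributes at most $C_w\Tr K_\eps\Pi_\eps^\perp\gamma_\eps$ in modulus. Taking the limit and then $m\to\infty$, we obtain
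\[
\limsup\big|\omega_\eps(\theta^2S_W^\eps)-\omega(\theta^2S_W)\big|\le C_w\Delta_\theta .
\]
Lemma~\ref{virial} also gives $|\omega_\eps((1-F^2)S_W^\eps)|\le C_w\omega_\eps((1-F^2)E^\eps_{\Lambda_2})$. Add these estimates, use \eqref{averages} and \eqref{sumdefect}, and let $F\uparrow1$. The result is
\[
|s_*-s(\omega)|\,\Big|\int W\Big|\le C_w\big((|\Lambda|+4)e_*-|\Lambda|e(\omega)\big).
\]
Choosing $\int W\ge|\Lambda|-1$ and letting $|\Lambda|\to\infty$ proves \eqref{defect}.\qed

\subsection{Local charges and currents}

In this subsection and the next, $c<\infty$. We identify $L^2_{\rm sym}(\R^k)$ unitarily with $L^2(C_k)$, where $C_k=\{x_1<\dots<x_k\}$. Then $H_c$ is $-\Delta$ with the boundary conditions $\beta_j\psi=0$ at $x_j=x_{j+1}$, where $\beta_j=\partial_{j+1}-\partial_j-c$. Let $\cB_k$ be the space of $\Phi\in L^2(\R^k)$ such that, for each $j$, the distribution $\beta_j\Phi$ is odd under $x_j\leftrightarrow x_{j+1}$. Part (a) of the next lemma is the Plancherel theorem for the Bethe ansatz \cite{Ga,HO}. We include a proof because it also gives (b).

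\begin{lem}\label{ext}
\begin{enumerate}[(a)]
\item Every $\psi\in L^2(C_k)$ has a unique extension $\tilde\psi\in\cB_k$. It satisfies $\|\tilde\psi\|^2=k!\|\psi\|^2$, and the extension map intertwines $H_c$ and $-\Delta$.
\item For an interval $J$, the values of $\tilde\psi$ on $J^k$ depend only on the values of $\psi$ on $C_k\cap J^k$. Moreover
\begin{equation}\label{onevar}
\int_J\D x_0\int_{C_{k-1}\cap J^{k-1}}|\tilde\psi(x_0,x)|^2\,\D x\le k\int_{C_k\cap J^k}|\psi|^2,
\end{equation}
and the same holds with $x_0$ as the last argument.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\mathcal S(\lambda)=\frac{\im\lambda+c}{\im\lambda-c}=1-2c\int_0^\infty\E^{-ct+\im\lambda t}\D t$. Let $U_j$ be the exchange of $x_j$ and $x_{j+1}$ followed by $\mathcal S(p_{j+1}-p_j)$. The $U_j$ generate a unitary representation $\pi\mapsto U_\pi$ of the symmetric group, and $\cB_k$ is its invariant subspace. The operator $U_\pi$ permutes the variables and then applies $\mathcal S(p_l-p_j)$ for each pair $j<l$ that has been put in the wrong order. Such a factor moves supports only in the direction of increasing $x_j$ and decreasing $x_l$.

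Extend $\psi$ by zero and consider $U_\pi\psi$ for $\pi\ne\rm id$. Let $j$ be the first position moved by $\pi$, and let $l>j$ be the position to which the $j$th smallest coordinate is sent. The factors $\mathcal S$ can only increase $x_j$ and decrease $x_l$. So $x_j>x_l$ is preserved and $U_\pi\psi$ vanishes on $C_k$. Thus $\tilde\psi=\sum_\pi U_\pi\psi\in\cB_k$ extends $\psi$. Likewise the smallest coordinate can only decrease and the largest can only increase. This proves the first claim in (b).

Smooth elements of $\cB_k$ satisfy the boundary conditions, so restriction to $C_k$ intertwines $\E^{\im t\Delta}$ and $\E^{-\im tH_c}$. For $\Phi\in\cB_k$ the mass of $\E^{\im t\Delta}\Phi$ in the cone $C_k$ is therefore constant. As $t\to\infty$ it tends to the mass of the Fourier transform of $\Phi$ in $C_k$. This is $\|\Phi\|^2/k!$, because the modulus of the Fourier transform is symmetric. This proves (a).

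For \eqref{onevar} we may assume that $\psi$ vanishes outside $J^k$. Enlarge the domain of integration to $\R\times C_{k-1}$. Since $\tilde\psi(x_0,\cdot)\in\cB_{k-1}$, the integral becomes $\|\tilde\psi\|^2/(k-1)!=k\|\psi\|^2$.
\end{proof}

The Fourier variables $\lambda_1,\dots,\lambda_k$ of $\tilde\psi$ are the \emph{rapidities}. We call $\psi$ \emph{regular} if the Fourier transform of $\tilde\psi$ is in $C_{\rm c}^\infty$. Regular functions form a core for $H_c$.

For $b_1\le\dots\le b_m$ and $s\in\R^m$ define $Z(b;s)\psi\in L^2(C_{k-m})$ as follows. To find its value at $x$, merge $b_1,\dots,b_m$ into the ordered list $x$, replace each $b_l$ by $b_l+s_l$ without reordering, and evaluate $\tilde\psi$. Thus $Z(b;0)$ is the product of the annihilation operators at $b_1,\dots,b_m$. We call $s$ \emph{outgoing} if
\[
s_1,\dots,s_i\le0\le s_{i+1},\dots,s_m\qquad\text{for some }0\le i\le m .
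\]

\begin{lem}\label{insert}
Let $J$ be an interval and $b\in J^m$. If $b+s\in J^m$, then $Z(b;s)$ acts only on $\cF(J)$. If the points are divided between disjoint intervals, each containing the shifted points as well, then $Z$ is the corresponding tensor product. Moreover
\[
\int_{s\text{ outgoing},\ b+s\in J^m}\|Z(b;s)\psi\|^2\,\D s\le(m+1)\,\big\langle\psi,N_J(N_J-1)\cdots(N_J-m+1)\psi\big\rangle .
\]
\end{lem}

\begin{proof}
As a function of any $r$ consecutive arguments, $\tilde\psi$ belongs to $\cB_r$. The arguments that lie in $J$ are consecutive. So the first two claims follow from Lemma~\ref{ext}.

For the inequality, fix the value $k$ of $N_J$ and the index $i$, and suppose $i<m$. Apply \eqref{onevar} on $J\cap[b_m,\infty)$ to $x_0=b_m+s_m$ and the arguments in this interval that follow it. This bounds the integral over $s_m$ by $(k-m+1)\|Z(b';s')\psi\|^2$, where $b'$ and $s'$ omit the last entry. Remove $s_{m-1},\dots,s_{i+1}$ in the same way, and then $s_1,\dots,s_i$ starting from the left. The factors are $k-m+1,\dots,k$.
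\end{proof}

We write functions on $\R^m$ as $G(\lambda)=\int\hat G(s)\E^{\im s\cdot\lambda}\D s$. If $\hat G\in L^2$ has compact support in the outgoing set, define the form
\[
[G]_b(\psi,\psi')=\int\hat G(s)\,\big\langle Z(b;0)\psi,Z(b;s)\psi'\big\rangle\,\D s .
\]
Let $\cD$ be the space of functions $g$ on $\R$ with $\hat g\in C_{\rm c}^\infty$. For $g\in\cD$ the divided difference
\[
g^\sharp(\lambda_1,\lambda_2)=\frac{g(\lambda_2)-g(\lambda_1)}{\lambda_2-\lambda_1}
\quad\text{has}\quad
\widehat{g^\sharp}(s)=\im\,\hat g(s_1+s_2)\operatorname{sgn}(s_1)\,\id(s_1s_2>0),
\]
which is supported in the outgoing set. For $b\in\R$ we define the charge, contact and current densities
\[
q_g(b)=[g]_b,\qquad\kappa_G(b)=[G]_{(b,b)},\qquad j_g(b)=2q_{\lambda g}(b)-c\,\kappa_{g^\sharp}(b).
\]
Suppose that $\hat g$ and $\hat G$ vanish if some $|s_l|>\ell$. Let $I$ be a unit interval and $J=I_\ell$. By Lemma~\ref{insert} the densities at $b\in I$ are local in $J$, and
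\begin{equation}\label{bounds}
\begin{split}
\int_I|q_g(b)(\psi,\psi')|\,\D b&\lesssim\|\hat g\|_2\,\|N_J^{1/2}\psi\|\,\|N_J^{1/2}\psi'\|,\\
\int_I|\kappa_G(b)(\psi,\psi')|\,\D b&\lesssim\|\hat G\|_2\,E_I(\psi,\psi)^{1/2}\,\|N_J\psi'\| .
\end{split}
\end{equation}
By Lemma~\ref{excl} all these forms are bounded by $1+E_J$. In a homogeneous state we denote their expectations per unit length by $q(g)$, $\kappa(G)$ and $j(g)$.

Call $g_1,g_2\in\cD$ an \emph{outgoing pair} if $\supp\hat g_1\subset(-\infty,0]$ or $\supp\hat g_2\subset[0,\infty)$. For such a pair, $G=g_1\otimes g_2$ and $W\in C_{\rm c}^\infty(\R)$ put
\[
Q_g(W)=\int W(b)q_g(b)\,\D b,\qquad\cA(W)=\iint_{b<b'}W(b)W(b')\,[G]_{(b,b')}\,\D b\,\D b' .
\]
We use the notation $[G_1]_b\circ[G_2]_{b'}=[G_1\otimes G_2]_{(b,b')}$, extended bilinearly. If $b'-b>2\ell$, this is the ordinary product of forms acting on different tensor factors.

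\begin{lem}\label{comm}
$Q_g(W)$ and $\cA(W)$ are test operators. With $\dot q_g=W'j_g-\im W''q_g$ and $\beta(\lambda)=\im(\lambda_2-\lambda_1)-c$,
\begin{align}
\im[H_c,Q_g(W)]&=\int\dot q_g(b)\,\D b,\label{commQ}\\
\im[H_c,\cA(W)]&=-\im\int W^2\kappa_{\beta G}+\iint_{b<b'}\Big(\dot q_{g_1}(b)\circ(Wq_{g_2})(b')+(Wq_{g_1})(b)\circ\dot q_{g_2}(b')\Big).\label{commA}
\end{align}
Products of such operators that are local in disjoint intervals are test operators and obey the Leibniz rule. If $b$ and $b'$ are restricted to a fixed bounded interval with $\ell$-neighbourhood $J$, the integrals of $j_{g_1}\circ q_{g_2}$, $q_{g_1}\circ j_{g_2}$ and $q_{g_1}\circ q_{g_2}$ against bounded weights are bounded by $N_J(1+E_J)$, and the last one also by $N_J^2$.
\end{lem}

\begin{proof}
Let $\psi,\psi'$ be regular. The functions $Q_g(W)\psi'$ and $\cA(W)\psi'$ are the restrictions to $C_k$ of
\[
\Xi=\sum_jW(x_j)g(p_j)\tilde\psi'\qquad\text{and}\qquad\Xi=\sum_{j<l}W(x_j)W(x_l)g_1(p_j)g_2(p_l)\tilde\psi',
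\]
respectively. Green's formula reads
\[
\langle H_c\psi,\Xi\rangle=\langle\psi,-\Delta\Xi\rangle-\sum_j\int_{x_j=x_{j+1}}\overline\psi\,\beta_j\Xi .
\]
In the interior, commuting with $-\Delta$ replaces one factor $W(x_j)$ by $-W''(x_j)-2\im W'(x_j)p_j$.

On the face $x_j=x_{j+1}=b$, any operator that is symmetric in $j$ and $j+1$ maps the odd function $\beta_j\tilde\psi'$ to a function with zero trace. For the first $\Xi$ only the terms in which $\beta_j$ differentiates $W$ remain. They equal
\[
W'(b)\,(p_{j+1}-p_j)\,g^\sharp(p_j,p_{j+1})\tilde\psi'=-\im c\,W'(b)\,g^\sharp(p_j,p_{j+1})\tilde\psi',
\]
because $p_{j+1}-p_j=-\im(\beta_j+c)$ and $g^\sharp$ is symmetric. This gives \eqref{commQ}. For the second $\Xi$, the same computation applies to the sum of the pairs $(j,l)$, $(j+1,l)$ with $l>j+1$, and to the sum of the pairs $(l,j)$, $(l,j+1)$ with $l<j$. The pair $(j,j+1)$ contributes $W(b)^2(\beta G)(p_j,p_{j+1})\tilde\psi'$. This gives \eqref{commA}. A product of operators in disjoint intervals acts on $\tilde\psi'$ by the product of the sums, by Lemma~\ref{insert}, and the computation is unchanged.

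All kernels in \eqref{commA} are supported in the outgoing set, since $g_1,g_2$ is an outgoing pair. For $N_J=k$, Lemma~\ref{insert} bounds the two-point terms by $k^2\|\psi\|\|\psi'\|$ and the three-point terms by $k^{1/2}E_J(\psi,\psi)^{1/2}k^{3/2}\|\psi'\|$. With Lemma~\ref{excl} this proves the stated bounds. They allow us to extend the identities from the core to $D(H_c)$.
\end{proof}

\begin{lem}\label{rapid}
For every homogeneous state there is a positive measure $\nu$ on $\R$, its \emph{rapidity distribution}, such that $q(g)=\nu(g):=\int g\,\D\nu$ for $g\in\cD$, and
\begin{equation}\label{pauli}
\nu(1)=\rho(\omega),\qquad\nu(\lambda^2)\le e(\omega),\qquad\nu\le\tfrac1{2\pi}+\cK\nu .
\end{equation}
\end{lem}

\begin{proof}
The operator $\sum_jg(p_j)$ preserves $\cB_k$, so $Q_g(1)$ is multiplication by $\sum_jg(\lambda_j)$. Let $\eta=1$ on $[0,R]$, with support in $[-1,R+1]$ and $|\eta'|\le2$. Let $\nu_R$ be the expectation of $R^{-1}\sum_j\delta_{\lambda_j}$ in $\omega^\eta$. As $R\to\infty$ we have $\nu_R(1)\to\rho(\omega)$ and $\limsup\nu_R(\lambda^2)\le e(\omega)$. By locality and \eqref{bounds}, $\nu_R(g)\to q(g)$ for $g\in\cD$. Hence $\nu_R$ converges weakly to a measure $\nu$ with the first two properties.

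Let $0\le g\in\cD$ and $g_*=g-\cK g$. Then $\hat g_*=(1-\E^{-c|s|})\hat g$ has compact support. By locality, if $\psi$ is supported in $[-1,R+1]^k$, then $\psi$ and $Q_{g_*}(1)\psi$ are supported in $J^k$ for an interval $J$ with $|J|=R+O(1)$. Expand both in eigenfunctions of $H_c$ on $J$ with periodic boundary conditions. By \cite{LL,Do} there is an orthogonal basis of Bethe functions $\psi_\lambda$, with real rapidities such that the values at $\lambda_1,\dots,\lambda_k$ of
\[
\vartheta(\lambda)=|J|\lambda+\sum_l2\arctan\frac{\lambda-\lambda_l}c
\]
differ by non-zero multiples of $2\pi$. By the formula $\tilde\psi=\sum U_\pi\psi$, the coefficient $\langle\psi_\lambda,\psi\rangle$ is a multiple of the Fourier transform of $\tilde\psi$ at $\lambda$. So $\langle\psi,Q_{g_*}(1)\psi\rangle$ is an average of $\sum_jg_*(\lambda_j)$ over such $\lambda$.

The spacing of the $\vartheta(\lambda_j)$ implies $\sum_jg(\lambda_j)\le\frac1{2\pi}\int g\vartheta'+\|g'\|_1$. Since $\vartheta'=|J|+\sum_l\varphi(\cdot-\lambda_l)$, this says $\sum_jg_*(\lambda_j)\le\frac{|J|}{2\pi}\int g+\|g'\|_1$. Dividing by $R$ gives $\nu(g-\cK g)\le\frac1{2\pi}\int g$. The non-negative elements of $\cD$ contain an approximate identity and its translates, so \eqref{pauli} follows.
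\end{proof}

\subsection{The interaction energy of stationary states}

\begin{lem}\label{bilinear}
Every stationary homogeneous state is a mixture of homogeneous states which satisfy
\begin{equation}\label{key}
\im\,\kappa\big(\beta\,g_1\otimes g_2\big)=j(g_1)\,\nu(g_2)-\nu(g_1)\,j(g_2)\qquad\text{for all outgoing pairs.}
\end{equation}
\end{lem}

\begin{proof}
We use the ergodic decomposition, see \cite[Chapters 6 and 7]{Ru} and \cite[Section 4.3]{BR}. A translation-invariant, locally normal state is the barycentre $\omega=\int\omega'\,\D\mathbb P(\omega')$ of locally normal states that are ergodic. This means that the cyclic vector spans the translation-invariant vectors of their GNS representation. Almost all $\omega'$ are homogeneous. They need not be stationary.

Let $h_1,\dots,h_r\in\cD$. Choose real functions $W_0,\dots,W_r\in C_{\rm c}^\infty$ supported in disjoint compact intervals, with $\int W_0^2=1$ and $\int W_l=1$ for $l\ge1$. Let $\zeta=1$ near an interval containing all the supports. For large $R$ we insert into \eqref{stat}
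\[
A=\frac1R\,\cA\big(W_0(\tfrac\cdot R)\big)\prod_{l=1}^r\frac1R\,Q_{h_l}\big(W_l(\tfrac\cdot R)\big),\qquad F=f\Big(\frac1R\sum_j\zeta\big(\tfrac{x_j}R\big)\Big).
\]
Let $\Theta_R(\omega')$ be the left side of \eqref{stat}, evaluated in $\omega'$. We claim that $|\Theta_R(\omega')|\lesssim1+e(\omega')$ and that, for ergodic $\omega'$,
\begin{equation}\label{Theta}
\lim_{R\to\infty}\Theta_R(\omega')=f\Big(\nu(1)\!\int\!\zeta\Big)^2\prod_l\nu(h_l)\,\Big[-\im\kappa(\beta G)+j(g_1)\nu(g_2)-\nu(g_1)j(g_2)\Big],
\end{equation}
with $\nu$, $\kappa$, $j$ referring to $\omega'$.

On $\supp F$ at most $MR$ particles lie in the interval where $A$ is local, for a fixed $M$. The projection onto this condition commutes with all factors, and we insert it where needed. By \eqref{bounds} and Lemma~\ref{comm}, the operators $R^{-1}Q$ and $R^{-2}\cA$ are then uniformly bounded. We expand $\im[H_c,A]$ with Lemma~\ref{comm} and write each integral over a current or contact density as an integral over $x$ of integrals over the cells $[x,x+1]$.

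Consider first the part of the double integral in \eqref{commA} where the second point lies within distance $2\ell+2$ of $x$. It carries one factor $1/R$ from $A$ and at least one from the derivative of $W_0$. By Lemma~\ref{comm} its contribution is
\[
\lesssim\omega'\big(\min(N_J/R,M)\,(1+E_J)\big)
\]
for a fixed interval $J$. This obeys the claimed bound and tends to zero by dominated convergence.

Up to errors $O((1+e(\omega'))/R)$, every other term of $\omega'(F^2\im[H_c,A])$ has the shape
\begin{equation}\label{shape}
\frac1R\int\varrho(x/R)\,\omega'(B_xO_x)\,\D x .
\end{equation}
Here $\varrho\in C_{\rm c}^\infty$, and $B_x$ is the integral of a contact or current density over $[x,x+1]$. It is local in $J+x$ and bounded by $1+E_{J+x}$. The operator $O_x$ is uniformly bounded and depends on the particles in $J+x$ only through their number. So \eqref{shape} is $\lesssim1+e(\omega')$. For the same reason, compressing $B_x$ to the spectral subspace $E_{J+x}\le m$ changes \eqref{shape} by an amount that vanishes as $m\to\infty$, uniformly in $R$. To compute the limit we may thus assume that $B_x$ is bounded.

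By the mean ergodic theorem, $R^{-1}\int\varrho(x/R)B'_x\,\D x$ converges on the cyclic vector to $\omega'(B')\int\varrho$, for any local $B'$ with $\omega'(B'^*B')<\infty$ and any piecewise continuous $\varrho$ of compact support. By Lemma~\ref{excl} this applies to the charges and to the particle number. The convergence passes to $F$ and to uniformly bounded products. There are three kinds of terms.
\begin{enumerate}[(i)]
\item The contact term has $\varrho=W_0^2$ and $O_x=F^2\prod R^{-1}Q_{h_l}$. It gives the first term in \eqref{Theta}.
\item In the two terms of the double integral, $O_x$ contains a further charge, integrated to the right or to the left of $x$. They give the other two terms in \eqref{Theta}, because $\iint_{\xi<\xi'}W_0'(\xi)W_0(\xi')=1=-\iint_{\xi<\xi'}W_0(\xi)W_0'(\xi')$.
\item If the commutator falls on $Q_{h_l}$, then $\varrho=W_l'$ and $O_x=F^2R^{-2}\cA\prod_{l'\ne l}R^{-1}Q_{h_{l'}}$ does not depend on $x$. The limit is zero because $\int W_l'=0$.
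\end{enumerate}
Finally, $\omega'(A\,\im[H_c,F^2])$ is $\lesssim1+e(\omega')$ by the Schwarz inequality. It contains the factor $(f^2)'(R^{-1}\sum\zeta(x_j/R))$. By the Schwarz inequality and the ergodic theorem we may replace this factor by its limit. What remains is a term of type (iii), with the particle current and $\varrho=\zeta'$. This proves \eqref{Theta}.

Since $\int\Theta_R\,\D\mathbb P=0$, the right side of \eqref{Theta} has $\mathbb P$-integral zero. The prefactors of the square bracket are bounded, form a family closed under products, and generate the $\sigma$-algebra of $\nu$. Hence the conditional expectation of the bracket given $\nu$ vanishes. For fixed $\nu$ the bracket is affine in $\omega'$. So the states obtained by averaging $\omega'$ conditionally on $\nu$ satisfy \eqref{key} almost surely, first for a countable dense set of outgoing pairs and then, by \eqref{bounds}, for all.
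\end{proof}

For a finite positive measure $\nu$ put
\[
(T_\nu h)(\lambda)=\int\varphi(\lambda-\lambda')\big(h(\lambda)-h(\lambda')\big)\,\nu(\D\lambda').
\]
This operator is symmetric with respect to $\nu$. Dividing by $1+\varphi*\nu$ and summing a Neumann series shows that $1+T_\nu$ is invertible on $C_{\rm b}(\R)$, with a bound depending only on $\nu(1)$. The function $t_\nu=T_\nu\lambda=(\lambda\varphi)*\nu$ is bounded. Define
\[
k_\nu=-2(1+T_\nu)^{-1}t_\nu,\qquad\veff=2\lambda+k_\nu,\qquad\text{so that}\quad(1+T_\nu)\veff=2\lambda .
\]

\begin{lem}\label{formula}
A homogeneous state that satisfies \eqref{key} has $j(g)=\nu(g\veff)$ for $g\in\cD$, and
\[
e_{\rm int}(\omega)=I[\nu]:=-\nu(\lambda k_\nu).
\]
\end{lem}

\begin{proof}
Let $\cX(\R^m)$ be the Fr\'echet space of $G$ such that $\langle\lambda\rangle G$ lies in all Sobolev spaces $H^n$. Equivalently, $\hat G$ and $\nabla\hat G$ are square integrable against every polynomial weight. By \eqref{bounds} and Lemma~\ref{excl}, $|\kappa(G)|\lesssim\ell(1+e(\omega))\|\hat G\|_2$ for kernels of range $\ell\ge1$. A dyadic decomposition in $s$ therefore extends $j$ continuously to $\cX(\R)$. It also extends $G\mapsto\kappa(\beta G)$ continuously to those $G\in\cX(\R^2)$ for which $\hat G$ is supported in the outgoing set $\{s_1\le0\}\cup\{s_2\ge0\}$.

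The products of outgoing pairs span a dense subspace of these $G$. To see this, shift $\hat G$ slightly in the direction $(-1,1)$, truncate and mollify it, and use a partition of unity subordinate to $\{s_1<0\}$ and $\{s_2>0\}$. Thus \eqref{key} extends to
\begin{equation}\label{key2}
\im\,\kappa(\beta G)=j\Big(\int\big[G(\cdot,\lambda')-G(\lambda',\cdot)\big]\nu(\D\lambda')\Big).
\end{equation}

Take $G=h^\sharp/\beta$ with $h\in\cD$. Then $\hat G(s)=-\int_0^\infty\E^{-ct}\,\widehat{h^\sharp}(s_1+t,s_2-t)\,\D t$ is supported in the outgoing set. The function $G$ and its derivatives are $O(\langle\lambda\rangle^{-2}(\langle\lambda_1\rangle^{-1}+\langle\lambda_2\rangle^{-1}))$, so $G\in\cX(\R^2)$. Moreover
\[
G(\lambda,\lambda')-G(\lambda',\lambda)=\frac\im c\,\varphi(\lambda-\lambda')\big(h(\lambda)-h(\lambda')\big).
\]
Hence \eqref{key2} says $c\kappa(h^\sharp)=j(T_\nu h)$. By the definition of $j$ this is
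\[
j\big((1+T_\nu)h\big)=2\nu(\lambda h).
\]
Since $\varphi\in\cX(\R)$ and $\nu$ has a finite first moment, $T_\nu$ is continuous on $\cX(\R)$, and the identity holds for all $h\in\cX(\R)$. For $g\in\cD$, the bounded function $h=(1+T_\nu)^{-1}g$ satisfies $h=(g+\varphi*(h\nu))/(1+\varphi*\nu)$ and so belongs to $\cX(\R)$. By the symmetry of $T_\nu$,
\[
j(g)=\nu\big(h\,(1+T_\nu)\veff\big)=\nu(g\veff),\qquad\text{that is,}\qquad c\,\kappa(g^\sharp)=-\nu(gk_\nu).
\]

It remains to let $g$ tend to $\lambda$. Choose $g\in\cD$ with $g(0)=0$ and $g'(0)=1$, and put $g_m(\lambda)=m\,g(\lambda/m)$. Then $-\nu(g_mk_\nu)\to I[\nu]$ by dominated convergence. The kernel of $g_m^\sharp=g^\sharp(\cdot/m)$ has range $\ell/m$ and $L^2$-norm $O(m)$. With $J_b=[b-\ell/m,b+\ell/m]$, Lemmas~\ref{insert} and \ref{excl} give
\[
\big|\kappa_{g_m^\sharp}(b)(\psi,\psi')\big|\lesssim\|Z(b,b;0)\psi\|\,\big(m\,E_{J_b}(\psi',\psi')\big)^{1/2}.
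\]
Since $m\int_0^1E_{J_b}\D b\lesssim E_{[-1,2]}$, the forms $c\int_0^1\kappa_{g_m^\sharp}(b)\,\D b$ are bounded by $E_{[-1,2]}$ uniformly for large $m$. On restrictions of regular functions they converge to the interaction energy in $[0,1]$, because $g_m^\sharp\to1$ locally uniformly with all derivatives. These restrictions are dense in the form domain. Hence $c\kappa(g_m^\sharp)\to e_{\rm int}(\omega)$.
\end{proof}

\subsection{Proof of Proposition~\ref{pressure}}

Let first $c<\infty$. Let $\lF$ and $\nu_0$ correspond to $\rho_0$ through \eqref{eos}, and let $\id_{\rm F}$ be the indicator of $[-\lF,\lF]$. The operator $\cK\id_{\rm F}$ has norm less than one on bounded functions. For continuous $f$ we can therefore define $f^\dr$ by $f^\dr=f+\cK\id_{\rm F}f^\dr$. In particular $2\pi\nu_0=\id_{\rm F}1^\dr$. All constants below are locally uniform in $\lF$.

\medskip\noindent\emph{The excess energy.}
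Choose $\mu$ such that the even function $\epsilon_0=(\lambda^2-\mu)^\dr$ vanishes at $\pm\lF$. This is possible because $1^\dr\ge1$. Integration by parts gives $\epsilon_0'=(2\lambda)^\dr$. Since $\varphi(\lambda-\lambda')\ge\varphi(\lambda+\lambda')$ for $\lambda,\lambda'\ge0$, the Neumann series shows $\epsilon_0'(\lambda)\ge2\lambda$ for $\lambda\ge0$. Thus $\epsilon_0$ has the sign of $\lambda^2-\lF^2$, and
\begin{equation}\label{dressed}
|\epsilon_0(\lambda)|\ge|\lambda^2-\lF^2| .
\end{equation}

Let $\nu$ be a finite positive measure with finite second moment and $\nu\le\frac1{2\pi}+\cK\nu$. Put
\[
\sigma=(\nu-\nu_0)-\id_{\rm F}\cK(\nu-\nu_0).
\]
Outside $[-\lF,\lF]$ we have $\sigma=\nu\ge0$, and inside $\sigma=\nu-\frac1{2\pi}-\cK\nu\le0$. The density of $|\sigma|$ is $\lesssim1+\nu(1)$. The definition of $f^\dr$ gives
\begin{equation}\label{dual}
(\nu-\nu_0)(f)=\sigma(f^\dr),\qquad\text{hence}\qquad\delta[\nu]:=(\nu-\nu_0)(\lambda^2-\mu)=\int|\epsilon_0|\,\D|\sigma|\ge0 .
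\end{equation}
Applied to the ground state distributions of other densities, this shows that $\mu=e_0'(\rho_0)$, and so $\nu_0(\lambda^2-\mu)=-P(\rho_0)$. For a homogeneous state, Lemma~\ref{rapid} now gives
\begin{equation}\label{split}
\delta(\omega)=\delta[\nu]+\big(e(\omega)-\nu(\lambda^2)\big)
\end{equation}
with both terms non-negative. This is the first claim. Using it with $2\rho_0$ in place of $\rho_0$, we also get $\rho(\omega)+e(\omega)\lesssim1+\delta(\omega)$, and likewise $\nu(1)\lesssim1+\delta[\nu]$.

\medskip\noindent\emph{The momentum flux.}
The inequality \eqref{linear} is preserved under mixtures. By Lemmas~\ref{bilinear} and \ref{formula} we may therefore assume $e_{\rm int}(\omega)=I[\nu]$. Since $0\le s(\omega)\le2e(\omega)$, we may also assume $\delta(\omega)\le1$, so that $\nu(1)\lesssim1$. Splitting the line according to whether $||\lambda|-\lF|\le\sqrt{\delta[\nu]}$, we obtain from \eqref{dressed} and \eqref{dual} the bound in total variation
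\begin{equation}\label{TV}
\|\nu-\nu_0\|\lesssim\|\sigma\|\lesssim\sqrt{\delta[\nu]} .
\end{equation}

Since $k_\nu=-T_\nu\veff$ and $T_\nu$ is symmetric,
\[
I[\nu]=\nu(t_\nu\veff)=\iint\varphi(\lambda-\lambda')(\lambda-\lambda')^2\,\nu(\D\lambda)\nu(\D\lambda')-2\nu\big(t_\nu(1+T_\nu)^{-1}t_\nu\big).
\]
All kernels here are bounded and Lipschitz, and $t_\nu$ and $T_\nu$ are linear in $\nu$. So $I$ has a bounded second derivative in total variation along the segment from $\nu_0$ to $\nu$, and
\[
I[\nu]=I[\nu_0]+(\nu-\nu_0)(f)+O\big(\|\nu-\nu_0\|^2\big).
\]
Here $f(\lambda)$ is the derivative at $\nu_0$ in the direction of the point mass at $\lambda$. It is even by reflection symmetry. It is bounded and Lipschitz because the kernels and $k_{\nu_0}$ are. Choose the constant $m_0$ such that $(f-m_0)^\dr$ vanishes at $\pm\lF$. This function is bounded and Lipschitz, so $|(f-m_0)^\dr|\lesssim|\epsilon_0|$ by \eqref{dressed}. Then \eqref{dual} gives $|(\nu-\nu_0)(f-m_0)|\lesssim\delta[\nu]$.

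Put $s[\nu]=2\nu(\lambda^2)-I[\nu]=\nu(\lambda\veff)$ and $m_1=2\mu-m_0$. With \eqref{TV} we have shown
\begin{equation}\label{almost}
\big|s[\nu]-s[\nu_0]-m_1(\nu(1)-\rho_0)\big|\lesssim\delta[\nu].
\end{equation}
It remains to identify the constants. For $\nu=\nu_0$ we have $1+\varphi*\nu_0=1^\dr$, and the equation for $\veff$ becomes $1^\dr\veff=(2\lambda)^\dr=\epsilon_0'$. Therefore
\[
s[\nu_0]=\frac1{2\pi}\int_{-\lF}^{\lF}\lambda\epsilon_0'\,\D\lambda=-\frac1{2\pi}\int_{-\lF}^{\lF}\epsilon_0\,\D\lambda=-\nu_0(\lambda^2-\mu)=P(\rho_0).
\]
Now insert into \eqref{almost} the ground state distribution of a nearby density $\rho$. It has $s[\nu]=P(\rho)$ and $\delta[\nu]=O((\rho-\rho_0)^2)$, so $m_1=P'(\rho_0)$. Finally $s(\omega)-s[\nu]=2(e(\omega)-\nu(\lambda^2))$, and \eqref{linear} follows from \eqref{split} and \eqref{almost}.

\medskip\noindent\emph{The case $c=\infty$.}
A homogeneous state is then also homogeneous for every finite coupling, with the same energy. The first claim for finite coupling says that $e(\omega)$ is at least the ground state energy at density $\rho(\omega)$. Letting the coupling tend to infinity gives $e(\omega)\ge\pi^2\rho(\omega)^3/3$, and so $\delta(\omega)\ge0$. Since $s=2e$ and $P(\rho)=2\pi^2\rho^3/3$, the left side of \eqref{linear} equals $2\delta(\omega)$.\qed

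\appendix

\section{The dynamical equations and their initial data}\label{app}

For fixed parameters, $v$ and $V$ are bounded and $V$ is smooth in time. Hence $H(t)$ is self-adjoint on a time-independent domain and generates a unitary evolution that preserves it. Since $e_0''>0$, the system \eqref{euler} is symmetrisable hyperbolic for $\rho>0$. So {\bf A3} holds with some $T>0$ for all smooth initial profiles with positive density.

We now construct data with $\delta_0=0$, assuming $N/L\to\int\rho(0)$. Fix a large $R$ and choose $\lfloor L/R\rfloor$ consecutive intervals of length $R$, centred at points $L\xi_i$. For large $L$ there are integers $k_i$ with $\sum k_i=N$ and $|k_i-R\rho(0,\xi_i)|\le2$. For each of the finitely many values $k$ that occur, let $\psi$ be the Dirichlet ground state of $H_c$ for $k$ particles in $[2,R-2]$. Its energy is $Re_0(k/R)+o(R)$, because the thermodynamic limit does not depend on the boundary conditions, cf.\ \cite{LSY}.

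Approximate $\psi$ in the form norm of $K$ by a finite combination $\psi'$ of eigenvectors, and let $\psi^\eps$ be the same combination of the $\phi_i^\eps$. Let $\theta=\prod_j\eta(x_j)$, with $\eta\in C_{\rm c}^\infty(1,R-1)$ equal to one on $[2,R-2]$. By the IMS formula and Lemma~\ref{few},
\[
\langle\theta\psi^\eps,K_\eps\theta\psi^\eps\rangle=\operatorname{Re}\langle K_\eps\psi^\eps,\theta^2\psi^\eps\rangle+\||\nabla\theta|\psi^\eps\|^2\longrightarrow\langle\theta\psi',K\theta\psi'\rangle .
\]
The term $\sum x_j^2$ converges separately. We thus obtain three-dimensional states supported over $(1,R-1)$ whose energy is, in the limit, as close to that of $\psi$ as we wish.

Translate these states to the intervals, multiply them by $\E^{\im u(0,\xi_i)\sum x_j}$, and take the normalised symmetric product. Different intervals do not interact. Since $e_0(\rho)-\mu\rho+P(\rho)=0$, each interval contributes $o(R)$ to $L\cE(0)$. Hence $\limsup\cE(0)$ tends to zero as $R\to\infty$. The construction can be carried out along a further subsequence of any subsequence, so $\inf_\Psi\cE(0)\to0$ by \eqref{lower}. Near-minimisers in $D(H(0))$ then have $\delta_0=0$.

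\end{document}
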